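# Breaking the square-root bottleneck at every polynomial aspect ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $C$ we construct, in deterministic polynomial time, matrices with $k^C$ columns and $k^{2-\varepsilon}$ rows that have the restricted isometry property of order $k$, where $\varepsilon=\varepsilon(C)>0$. Earlier explicit constructions with a subquadratic number of rows apply only to nearly square matrices. Ours has $o(k^2)$ rows even for a slightly superpolynomial number of columns.

## 1. Introduction

The restricted isometry constant $\delta_k(\Phi)$ of an $m\times N$ matrix $\Phi$ is the least $\delta$ such that
$$\big|\|\Phi\alpha\|_2^2-\|\alpha\|_2^2\big|\le\delta\|\alpha\|_2^2$$
for every $\alpha$ with at most $k$ nonzero entries. A small $\delta_{2k}$ guarantees stable recovery of every $k$-sparse signal from noisy measurements [3]. Random matrices achieve this with $m=O(k\log N)$.

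Tao [14] asked for *explicit* examples, meaning matrices produced deterministically in time polynomial in their size. Worst-case coherence certifies the property only when $m$ is at least of order $k^2$. This is the *square-root bottleneck*. Mixon, Bajwa and Calderbank [10] pass it for deterministic frames by using average coherence, but their guarantees hold only for most supports.

For all supports, the state of the art is as follows.

| Construction | Rows $m$ | Columns $N$ |
|---|---|---|
| Coherence, e.g. DeVore [4] | $O_C(k^2)$ | $k^C$, any $C$ |
| Bourgain, Dilworth, Ford, Konyagin, Kutzarova [2]; Ford, Kutzarova, Shakan [5] | $O(k^{2-\varepsilon_0})$, $\varepsilon_0=3.26\cdot10^{-7}$ | at most $k^{2+\varepsilon_0}$ |
| Kümmerle, Mixon [8] | $k^{3/2+o(1)}$ | of order $m\log m$ |
| **This paper** | $k^{2-\varepsilon(C)}$ | $k^C$, any $C$ |

The estimate in [8] allows more columns at the cost of a smaller $k$, but it beats the bottleneck only while $N<m^{13/12}$. So the known constructions beyond the bottleneck compress only slightly. To my knowledge, no explicit construction with $m\le k^{2-c}$, $c>0$, was known even for $N=k^3$.

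We remove the restriction on the aspect ratio. Throughout, $\log=\log_2$.

**Theorem 1.** There are an absolute constant $k_0$ and a deterministic algorithm with the following property. Let $C\ge2$ be an integer and put $\varepsilon=2^{-700C}$. Let $k\ge k_0$ be an integer with $\log k\ge\varepsilon^{-2}$, and let $N=k^C$. In time $N^{O(1)}$, the algorithm outputs a real $m\times N$ matrix $\Phi$ with unit columns such that
$$m\le k^{2-\varepsilon}\qquad\text{and}\qquad\delta_k(\Phi)\le k^{-\varepsilon}.$$
The exponent in the running time is absolute, and $\Phi$ is a scalar multiple of a $\{0,\pm1\}$ matrix.

Thus $k\ge m^{1/2+\varepsilon/4}$ while $N\ge m^{C/2}$. The theorem is uniform in $C$, so we may also take $C=\lfloor(\log\log k)/1400\rfloor$.

**Corollary 2.** For all large $k$ there are explicit matrices with $k^{\Omega(\log\log k)}$ columns, at most $k^2\,2^{-\sqrt{\log k}}$ rows, and $\delta_k\le2^{-\sqrt{\log k}}$.

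The saving $\varepsilon(C)$ is very small, and I have not optimized it. For nearly square matrices, the exponent in [8] remains much better.

### Outline

Hash the columns into $R$ buckets in $R$ different ways. Within each bucket, use an inner frame in $\mathbb R^d$ of coherence about $d^{-1/2}$. This standard scheme has $R^2d$ rows and handles sparsity about $R\sqrt d$, which is exactly the bottleneck. We keep $R$ buckets but use only $R/\Gamma$ hash functions, where $\Gamma$ is a small power of $k$. Two ingredients make this possible.

* **An inner frame (Section 3)** in which every sufficiently large set of columns beats the coherence bound by a factor of about $\Gamma$. Its columns are the leaves of a tree, and the leaves below a node lie in a common subspace. An incidence theorem shows that a test vector cannot correlate well with the leaves below many nodes at once.
* **A hash family (Section 4)** that spreads almost all of a sparse vector evenly. Coherence controls the evenly spread part. The rest may pile up in a few buckets, and the inner frame controls it.

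Several ideas come from the theory of randomness extractors. These are condensing by point-line incidences [15], small-bias sign patterns [12], the second-moment analysis of universal hashing [7], and conditioning on a short block of a source [11]. The polynomial hashing follows DeVore [4].

## 2. Tools and parameters

Norms without a subscript are Euclidean, and $[L]=\{1,\dots,L\}$. We use two published theorems.

**Incidence theorem** (Stevens and de Zeeuw [13, Theorem 3], special case). If $p$ is prime and $n\le p^{5/4}$, then $n$ points and $n$ lines in $\mathbb F_p^2$ have $O(n^{22/15})$ incidences.

**Expander theorem** (Guruswami, Umans and Vadhan [6, Theorem 3.3]). Let $E\in\mathbb F_q[X]$ be irreducible of degree $r$, and let $h,b$ be positive integers. For $f\in\mathbb F_q[X]$ of degree less than $r$, put $f^{(j)}=f^{h^j}\bmod E$. Then every set $\mathcal F$ of at most $h^b$ such polynomials satisfies
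$$\big|\{(\theta,f^{(0)}(\theta),\dots,f^{(b-1)}(\theta)):f\in\mathcal F,\ \theta\in\mathbb F_q\}\big|\ge\big(q-(r-1)(h-1)b\big)|\mathcal F|.$$

We also need two standard lemmas.

**Lemma 3.** If the unit vectors $\phi_1,\dots,\phi_n$ have pairwise inner products at most $\mu$ in absolute value, then for every $u$,
$$\frac1n\sum_i\langle u,\phi_i\rangle^2\le\Big(\frac1n+\mu\Big)\|u\|^2.$$

*Proof.* Their Gram matrix has norm at most $1+n\mu$. ∎

**Lemma 4.** Given $b_1,\dots,b_K\in\mathbb Q^n$, one can find in deterministic polynomial time a vector $\sigma\in\{\pm1\}^n$ such that $|\langle\sigma,b_i\rangle|\le\ln(4K)\,\|b_i\|$ for all $i$.

*Proof.* We use the method of conditional expectations [1]. Discard zero vectors and put $F=\sum_i\cosh(\langle\sigma,b_i\rangle/\|b_i\|)$. For uniformly random signs, $\mathbb EF\le Ke^{1/2}$. After some signs are fixed, the conditional expectation is an explicit sum of products of hyperbolic cosines.

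Fix the signs one at a time, each time taking the smaller conditional expectation, computed to within $1/(10n)$. At the end $F\le2K$, which gives the claim. ∎

### Parameters

Fix $C,\varepsilon,k,N$ as in Theorem 1. Let $A$ be the largest power of two with $A^{300}\le k$, and put $r=301C+1$. For large $k$ we have $k\le A^{301}$, so
$$N\le A^{r-1},\qquad A^r\le N^2.$$

Let $\Gamma$ be the power of two with $k^{20\varepsilon}\le\Gamma<2k^{20\varepsilon}$. Define
$$L_1=\Gamma^2,\qquad L_{l+1}=L_l^4\quad(1\le l<r),\qquad H=L_r.$$
Choose a prime $p\in[H^{1000},2H^{1000}]$, and put
$$d=\frac{p^3H}{\Gamma^2},\qquad\eta=(p^3H)^{-1/2}=\frac1{\Gamma\sqrt d}.$$

We have $d\le H^{3002}$ and $H\le k^{42\cdot2^{602C}\varepsilon}$. Since $3002\cdot42\cdot r\cdot2^{-98C}\le1/301$, and since $d\ge p^3\ge\Gamma^2$, we obtain
$$d^r\le A,\qquad\Gamma\le\sqrt d,\qquad1/d\le\eta.\tag{1}$$

We write $X\lesssim Y$ to mean $X\le(\log N)^{O(r)}Y$, with an absolute implied constant. The hypothesis $\log k\ge\varepsilon^{-2}$ gives $r=O(\log\log k)$. For large $k$, every hidden factor is therefore at most
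$$2^{O((\log\log k)^2)}\le2^{\sqrt{\log k}}\le k^\varepsilon.\tag{2}$$

Every use of Lemma 4 below has $K\le N^{O(1)}$. Fix $\lambda=O(\log N)$ that exceeds $r\log A$ and all the resulting numbers $\ln(4K)$.

## 3. The inner frame

Let $\mathcal A=\mathbb F_2^{\log A}$, an alphabet of size $A$. View the words in $\mathcal A^l$ as the nodes at depth $l$ of a tree. Its leaves are the words $x\in\mathcal A^r$. Write $x|l$ for the prefix of $x$ of length $l$.

**Proposition 5.** In time $N^{O(1)}$ one can construct vectors $\psi_x\in\{\pm d^{-1/2}\}^d$, for $x\in\mathcal A^r$, with the following properties.

**(a)** If $x$ and $x'$ have different first letters, then $|\langle\psi_x,\psi_{x'}\rangle|\lesssim d^{-1/2}$.

**(b)** For all real coefficients $c=(c_x)$,
$$\Big\|\sum_xc_x\psi_x\Big\|^2\lesssim A^2\|c\|_2^2+\eta\|c\|_1^2.$$

A coherence argument could at best give $d^{-1/2}$ in place of $\eta$ in (b). The gain of $\Gamma$ here is the source of the saving in Theorem 1.

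### 3.1 Projections

For $j\in\mathbb F_p$, define $\pi_j:\mathbb F_p^3\to\mathbb F_p^2$ by
$$\pi_j(s_1,s_2,s_3)=(s_1+js_3,\ s_2+js_3^2).$$

**Lemma 6.** If $j\ne j'$ and $|T|,|T'|\le p^{1.01}$, then $|\pi_j^{-1}(T)\cap\pi_{j'}^{-1}(T')|=O(p^{1.49})$.

*Proof.* Put $\gamma=j-j'$, $z=\pi_j(s)$ and $z'=\pi_{j'}(s)$. Then $z-z'=\gamma(s_3,s_3^2)$, so the pair $(z,z')$ determines $s$. Also $\gamma(z_2-z_2')=(z_1-z_1')^2$. This says that the point $(z_1,\gamma z_2-z_1^2)$ lies on the line with slope $-2z_1'$ and intercept $(z_1')^2+\gamma z_2'$.

Distinct $z$ give distinct points, and distinct $z'$ give distinct lines. Enlarge $T$ and $T'$ to size $\lfloor p^{1.01}\rfloor$ and apply the incidence theorem, noting that $1.01\cdot22/15<1.49$. ∎

### 3.2 Construction

For $1\le l<r$, let $Y_l=[L_l]^3$. Since $|Y_l|=L_{l+1}/L_l$, the set
$$\mathbb F_p^3\times Y_1\times\dots\times Y_{r-1}$$
has exactly $d$ elements. It indexes the coordinates of the frame.

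**Selectors.** For each node $v$ at depth $l$, where $1\le l<r$, choose $\tau_v:Y_l\to[L_l]$ so that distinct nodes at that depth satisfy
$$|\{y:\tau_v(y)=\tau_{v'}(y)\}|\le\lambda L_l^2.\tag{3}$$
To do this, identify $[L_l]$ with the field of order $L_l$. Give the nodes distinct polynomials of degree less than $r\log A$, and evaluate them at the first coordinate of $y$. When $j\in[L_l]$ is used as a subscript of $\pi$, we read it as an integer modulo $p$.

We now choose three families of signs, in order.

**First signs.** For each such node $v$ and each $y\in Y_l$, choose $\sigma_{v,y}:\mathbb F_p^2\to\{\pm1\}$. We require that any four of these functions with distinct indices satisfy
$$\Big|\sum_z\sigma_{v_1,y_1}(z)\,\sigma_{v_2,y_2}(z)\,\sigma_{v_3,y_3}(z)\,\sigma_{v_4,y_4}(z)\Big|\le\lambda p.\tag{4}$$
Choose the functions one at a time, applying Lemma 4 to all products of three earlier ones.

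**Second signs.** Given $\rho_v:Y_l\to\{\pm1\}$ and $s\in\mathbb F_p^3$, define unit vectors $\xi_v(s)\in\mathbb R^{Y_l}$ and $\tilde\xi_v(s)\in\mathbb R^{Y_l\times[L_l]}$ by
$$\xi_v(s)_y=L_l^{-3/2}\rho_v(y)\,\sigma_{v,y}\big(\pi_{\tau_v(y)}(s)\big),\qquad\tilde\xi_v(s)_{y,j}=\xi_v(s)_y\,\mathbf 1[\tau_v(y)=j].$$
Choose the $\rho_v$ one at a time so that, for all $s$ and all distinct $v,v'$ at depth $l$,
$$|\langle\xi_v(s),\xi_{v'}(s)\rangle|\le\lambda L_l^{-3/2},\qquad|\langle\tilde\xi_v(s),\tilde\xi_{v'}(s)\rangle|\le\lambda^2L_l^{-2}.\tag{5}$$
Once $\rho_{v'}$ is fixed, both inner products are linear forms in $\rho_v$ whose nonzero coefficients are $\pm L_l^{-3}$. The first has $L_l^3$ nonzero coefficients, and by (3) the second has at most $\lambda L_l^2$. So Lemma 4 gives (5).

**Third signs.** For a leaf $x$ and a function $\chi_x:\mathbb F_p^3\to\{\pm1\}$, put
$$\psi_x=p^{-3/2}\sum_{s\in\mathbb F_p^3}\chi_x(s)\,e_s\otimes\xi_{x|1}(s)\otimes\dots\otimes\xi_{x|(r-1)}(s).$$
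For $1\le l<r$, let $\tilde\psi_x^{\,l}$ be the unit vector obtained by replacing the factor $\xi_{x|l}(s)$ with $\tilde\xi_{x|l}(s)$.

For $x\ne x'$, each of $\langle\psi_x,\psi_{x'}\rangle$ and $\langle\tilde\psi_x^{\,l},\tilde\psi_{x'}^{\,l}\rangle$ has the form $p^{-3}\sum_s\chi_x(s)\chi_{x'}(s)b(s)$. Here $b(s)$ is a product of inner products that are already fixed. Using Lemma 4, choose the $\chi_x$ one at a time so that each such expression is at most $\lambda p^{-3/2}\max_s|b(s)|$ in absolute value.

Suppose $x|l\ne x'|l$. Then all longer prefixes differ too. Apply (5) to the factors at depths $l,\dots,r-1$, and bound the other factors by $1$. Since $\prod_{i=l}^{r-1}L_i^3=H/L_l$, we get
$$|\langle\psi_x,\psi_{x'}\rangle|\lesssim\eta\sqrt{L_l}\qquad(x|l\ne x'|l,\ 1\le l\le r),\tag{6}$$
$$|\langle\tilde\psi_x^{\,l},\tilde\psi_{x'}^{\,l}\rangle|\lesssim\eta\qquad(x|l\ne x'|l,\ 1\le l<r).\tag{7}$$

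The case $l=1$ of (6) is Proposition 5(a). All index sets have size $N^{O(1)}$, so the construction takes time $N^{O(1)}$.

### 3.3 The main estimate

**Lemma 7.** Fix $1\le l<r$, and let $\mathcal V$ be a set of $d$ nodes at depth $l$. Let $\mathcal X$ consist of $d$ leaves below each node of $\mathcal V$, all with distinct prefixes of length $l+1$. Then every unit vector $u\in\mathbb R^d$ satisfies
$$\frac1{|\mathcal X|}\sum_{x\in\mathcal X}\langle u,\psi_x\rangle^2\lesssim\eta.$$

*Proof.* Write $L=L_l$, and note that $L^4\le H$. For $s\in\mathbb F_p^3$ and $y\in Y_l$, let $u_{s,y}$ be the block of $u$ with first coordinate $s$ and $Y_l$-coordinate $y$. For $j\in[L]$, define
$$w_j(z)=\sum_{s:\,\pi_j(s)=z}\ \sum_y\|u_{s,y}\|^2,\qquad T_j=\{z:w_j(z)>p^{-1.01}\}.$$
Each $w_j$ has total mass $1$, so $|T_j|\le p^{1.01}$. Put
$$J(s)=\{j\in[L]:\pi_j(s)\in T_j\}.$$

For a leaf $x$ below $v\in\mathcal V$, divide the blocks $(s,y)$ into three classes:

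1. $|J(s)|\ge2$;
2. $J(s)=\{\tau_v(y)\}$;
3. $|J(s)|\le1$ and $\tau_v(y)\notin J(s)$.

Write $\langle u,\psi_x\rangle=I_1(x)+I_2(x)+I_3(x)$ accordingly. It suffices to show that each $I_i^2$ has average $\lesssim\eta$ over $\mathcal X$.

**Class 1.** By Lemma 6, only $O(L^2p^{1.49})$ points $s$ have $|J(s)|\ge2$. Each $s$ carries squared norm $p^{-3}$ of $\psi_x$. By Cauchy–Schwarz,
$$I_1(x)^2\lesssim L^2p^{-0.01}p^{-3/2}\le H^{-9}p^{-3/2}\le\eta.$$

**Class 2.** Define $\tilde u$ by $\tilde u_{s,y,j}=u_{s,y}\mathbf 1[J(s)=\{j\}]$. This vector does not depend on $x$, has norm at most $1$, and satisfies $I_2(x)=\langle\tilde u,\tilde\psi_x^{\,l}\rangle$.

Partition $\mathcal X$ into $d$ groups, each containing one leaf below every node of $\mathcal V$. Apply Lemma 3 and (7) to each group. The average of $I_2^2$ is $\lesssim1/d+\eta\lesssim\eta$.

**Class 3.** Let $u^v$ be the restriction of $u$ to the blocks of class 3 for $v$. Consider the subspace of vectors whose $s$-block has $\xi_v(s)$ as its tensor factor in $\mathbb R^{Y_l}$, for every $s$. Let $P_v$ be the orthogonal projection onto this subspace.

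The subspace contains $\psi_x$ for every leaf $x$ below $v$, so $I_3(x)=\langle P_vu^v,\psi_x\rangle$. Apply Lemma 3, together with (6) at depth $l+1$. Since $\sqrt{L_{l+1}}=L^2$, we get
$$\frac1d\sum_{x\in\mathcal X,\ x|l=v}I_3(x)^2\lesssim\eta L^2\|P_vu^v\|^2.$$
It remains to prove
$$\frac1d\sum_{v\in\mathcal V}\|P_vu^v\|^2\lesssim L^{-2}.\tag{8}$$

Group the indices $y$ by the value $j=\tau_v(y)$, and apply Cauchy–Schwarz in $j$:
$$\begin{aligned}\|P_vu^v\|^2&=\sum_{s:\,|J(s)|\le1}\Big\|\sum_{j\notin J(s)}\ \sum_{y:\,\tau_v(y)=j}\xi_v(s)_y\,u_{s,y}\Big\|^2\\&\le L\sum_{j\in[L]}\ \sum_{s:\,\pi_j(s)\notin T_j}\Big\|\sum_{y:\,\tau_v(y)=j}\xi_v(s)_y\,u_{s,y}\Big\|^2.\end{aligned}$$

Expand the squares. The diagonal terms contribute at most $L\cdot L^{-3}=L^{-2}$. For the other terms, define
$$W_{j,y,y'}(z)=\mathbf 1[z\notin T_j]\sum_{s:\,\pi_j(s)=z}\langle u_{s,y},u_{s,y'}\rangle\qquad(y\ne y').$$
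When $\tau_v(y)=j$, the entry $\xi_v(s)_y$ depends on $s$ only through $\pi_j(s)$. Taking absolute values, and then dropping the condition $\tau_v(y)=\tau_v(y')=j$, we obtain
$$\|P_vu^v\|^2\le L^{-2}+L^{-2}\sum_j\sum_{y\ne y'}\big|\langle W_{j,y,y'},\,\sigma_{v,y}\sigma_{v,y'}\rangle\big|.\tag{9}$$

Fix $(j,y,y')$. The function $W=W_{j,y,y'}$ does not depend on $v$. It vanishes on $T_j$ and satisfies $|W|\le w_j$, so $\|W\|^2\le p^{-1.01}$.

By (4), the $d$ unit vectors $p^{-1}\sigma_{v,y}\sigma_{v,y'}$, for $v\in\mathcal V$, have pairwise inner products at most $\lambda/p$ in absolute value. Lemma 3 gives
$$\frac1d\sum_{v\in\mathcal V}\langle W,\sigma_{v,y}\sigma_{v,y'}\rangle^2\le p^2\,p^{-1.01}\Big(\frac1d+\frac\lambda p\Big)\lesssim p^{-0.01}\le H^{-10}.$$
Thus each absolute value in (9) has average $\lesssim H^{-5}$ over $v$. There are at most $L^7\le H^2$ of them. This proves (8), and with it the lemma. ∎

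### 3.4 Proof of Proposition 5(b)

Let $\eta^*\lesssim\eta$ be the bound in Lemma 7. Fix a unit vector $u$, and put
$$\mathcal L=\{x:\langle u,\psi_x\rangle^2>\eta^*\}.$$
Consider the tree of prefixes of elements of $\mathcal L$. Let $n_l$ be its number of nodes at depth $l$.

At each depth $1\le l<r$, fewer than $d$ nodes of this tree have $d$ or more children. Otherwise $\mathcal L$ would contain a set $\mathcal X$ contradicting Lemma 7. Hence
$$n_1\le A,\qquad n_{l+1}\le dn_l+dA.$$
It follows that $n_{l+1}+2A\le d(n_l+2A)$. By (1),
$$|\mathcal L|=n_r\le3Ad^{r-1}\le A^2.$$

Treating the leaves inside and outside $\mathcal L$ separately gives
$$\Big\langle u,\sum_xc_x\psi_x\Big\rangle\le A\|c\|_2+\sqrt{\eta^*}\,\|c\|_1.$$
Take the supremum over $u$ and square. ∎

## 4. Proof of Theorem 1

### 4.1 The matrix

Put $B=A^8$ and $\mathbb F=\mathbb F_B$. Choose a power of two $Q$ such that $R=B^{25}Q$ satisfies
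$$k\,\Gamma^{1/4}\le R\sqrt d<2k\,\Gamma^{1/4}.\tag{10}$$
Then $Q\ge A$, because $k\ge A^{300}$ and $d\le A$.

Since $N\le A^{r-1}$, we can assign to each column index $i\in[N]$ a word $x(i)\in\mathcal A^{r-1}$ and three polynomials of degree less than $r$,
$$f_i\in\mathbb F[X],\qquad F_i\in\mathbb F_{B^{24}}[X],\qquad G_i\in\mathbb F_Q[X],$$
so that each of the four assignments is injective.

Use the construction in the expander theorem with $q=B$, $h=A^2$ and $b=12$. For $\theta\in\mathbb F$, put
$$z_\theta(i)=\big(f_i^{(0)}(\theta),\dots,f_i^{(11)}(\theta)\big)\in\mathbb F^{12}.$$

Fix a set $\Theta\subseteq\mathbb F$ of size $B/\Gamma$, and a surjective $\mathbb F_2$-linear map $\iota:\mathbb F\to\mathcal A$. A *seed* is a triple
$$\omega=(\theta,t,t')\in\Omega=\Theta\times\mathbb F_{B^{24}}\times\mathbb F_Q.$$
Through a fixed bijection, we also regard $t$ as a pair $(t_1,t_2)\in\mathbb F^{12}\times\mathbb F^{12}$. For $z=(z_0,\dots,z_{11})\in\mathbb F^{12}$, define
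$$g_{\theta,t}(z)=t_1\cdot z+\theta^rz_0\in\mathbb F,\qquad a_t(z)=\iota(t_2\cdot z)\in\mathcal A.$$

The seed $\omega$ gives column $i$ a *bucket* and a *leaf*:
$$\mathsf b_\omega(i)=\big(g_{\theta,t}(z_\theta(i)),\,F_i(t),\,G_i(t')\big),\qquad x_\omega(i)=\big(a_t(z_\theta(i)),\,x(i)\big)\in\mathcal A^r.$$
Distinct columns receive distinct leaves. The $i$th column of $\Phi$ is the unit vector
$$\Phi_i=|\Omega|^{-1/2}\sum_{\omega\in\Omega}e_\omega\otimes e_{\mathsf b_\omega(i)}\otimes\psi_{x_\omega(i)}.$$

There are $R/\Gamma$ seeds and $R$ buckets. By (10),
$$m=R^2d/\Gamma<4k^2\Gamma^{-1/2}\le k^{2-\varepsilon}.$$
Every entry is $0$ or $\pm(|\Omega|d)^{-1/2}$. The prime $p$, the fields and the irreducible polynomial can all be found by exhaustive search. The whole construction therefore takes time $N^{O(1)}$.

### 4.2 Two collision bounds

All probabilities and expectations below are over uniform seeds.

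Fix $i\ne i'$ and $t$. The difference $g_{\theta,t}(z_\theta(i))-g_{\theta,t}(z_\theta(i'))$ is the value at $\theta$ of
$$X^r(f_i-f_{i'})+(\text{a polynomial of degree less than }r).$$
This polynomial is nonzero and has degree less than $2r$. Counting its roots, and those of $F_i-F_{i'}$ and $G_i-G_{i'}$, gives
$$\Pr[\mathsf b_\omega(i)=\mathsf b_\omega(i')]\le\frac{2r\Gamma}B\cdot\frac r{B^{24}}\cdot\frac rQ=:\kappa,\qquad\kappa\lesssim\frac\Gamma R.\tag{11}$$
In particular, $|\langle\Phi_i,\Phi_{i'}\rangle|\le\kappa$.

Call the pair $(g_{\theta,t}(z),a_t(z))$ the *cell* of $z$. There are $AB$ cells. If $z\ne z'$, then $t_1\cdot(z-z')$ and $t_2\cdot(z-z')$ are independent and uniform. So for every $\theta$,
$$\Pr_t[z\text{ and }z'\text{ have the same cell}]=\frac1{AB}.\tag{12}$$

### 4.3 Decomposing a sparse vector

Fix a real unit vector $\alpha$ with support $S$, where $|S|\le k$. Complex vectors are handled by taking real and imaginary parts. For $\theta\in\Theta$ and $z\in\mathbb F^{12}$, put
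$$S_{\theta,z}=\{i\in S:z_\theta(i)=z\},\qquad w_\theta(z)=\sum_{i\in S_{\theta,z}}\alpha_i^2,$$
$$\nu_\theta(z)=w_\theta(z)+\frac{|S_{\theta,z}|}k+B^{-12}.$$
For each $\theta$, the total mass of $\nu_\theta$ is at most $3$.

Call $z$ *popular for $\theta$* if $\nu_\theta(z)>3B^{-2}$. There are at most $B^2$ popular values for each $\theta$, and so at most $B^3$ popular pairs $(\theta,z)$.

**Exceptional columns.** Let $S_0$ be the set of $i\in S$ such that $z_\theta(i)$ is popular for at least $13rh$ values of $\theta$. We claim that $|S_0|<B^3$.

Otherwise, take $B^3=h^{12}$ elements $i$ of $S_0$. As $\theta$ ranges over $\mathbb F$, they produce at most
$$B^3+(B-13rh)B^3<(B-12rh)B^3$$
distinct pairs $(\theta,z_\theta(i))$. This contradicts the expander theorem.

Let $\beta$ be $\alpha$ with its entries in $S_0$ set to zero. The matrix $\Phi^{\mathsf T}\Phi-I$ has zero diagonal, and its entries are at most $\kappa$ in absolute value. By (1), (10) and (11), $\kappa\lesssim\Gamma\sqrt d/k\le A/k$. Therefore
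$$\begin{aligned}\Big|\big(\|\Phi\alpha\|^2-\|\alpha\|^2\big)-\big(\|\Phi\beta\|^2-\|\beta\|^2\big)\Big|&\le2\kappa\|\alpha-\beta\|_1\|\alpha\|_1\\&\le2\kappa B^{3/2}k^{1/2}\lesssim A^{-1}.\end{aligned}\tag{13}$$

**Overloaded cells.** For fixed $(\theta,t)$, the *load* $\ell(c)$ of a cell $c$ is the total $\nu_\theta$-mass of the unpopular $z$ whose cell is $c$. The mean load $\bar\ell$ is at most $3/(AB)$ and does not depend on $t$. By (12),
$$\mathbb E_t\sum_c(\ell(c)-\bar\ell)^2\le\sum_{z\text{ unpopular}}\nu_\theta(z)^2\le9B^{-2}.$$

Call $c$ *overloaded* if $\ell(c)>6/(AB)$. Such a cell satisfies $(\ell(c)-\bar\ell)^2\ge\ell(c)^2/4\ge\ell(c)/(AB)$. Hence
$$\mathbb E_t\sum_{c\text{ overloaded}}\ell(c)\le9A/B.\tag{14}$$

**Good and bad entries.** Call $i\in S\setminus S_0$ *bad* for $(\theta,t)$ if $z_\theta(i)$ is popular or its cell is overloaded. Otherwise call it *good*. Split $\beta=\beta^{\mathrm{good}}+\beta^{\mathrm{bad}}$ accordingly. This splitting depends on $(\theta,t)$ but not on $t'$.

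By the definition of $S_0$, the inequality $w_\theta\le\nu_\theta$, and (14),
$$\mathbb E\|\beta^{\mathrm{bad}}\|^2\le\frac{13rh\,\Gamma}B+\frac{9A}B\lesssim A^{-5}.\tag{15}$$

Write $\Phi\beta=U+V$. In the block of rows belonging to each seed, $U$ is the contribution of the good entries and $V$ is that of the bad entries.

### 4.4 The bad entries

Apply Proposition 5(b) in every bucket, sum over the buckets, and average over the seeds:
$$\|V\|^2\lesssim A^2\,\mathbb E\|\beta^{\mathrm{bad}}\|^2+\eta\,\mathbb E\sum_{i,i'}|\beta_i^{\mathrm{bad}}\beta_{i'}^{\mathrm{bad}}|\,\mathbf 1[\mathsf b_\omega(i)=\mathsf b_\omega(i')].$$
The terms with $i=i'$ are absorbed by the first summand. By (11), the other terms contribute at most $\eta\kappa\|\alpha\|_1^2\le\eta\kappa k$. Using (15), (10) and $\eta\Gamma=d^{-1/2}$, we get
$$\|V\|^2\lesssim A^{-3}+\frac k{R\sqrt d}\lesssim\Gamma^{-1/4}.\tag{16}$$
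Here the factor $\Gamma$ gained by the inner frame cancels the factor $\Gamma$ in (11) lost by using fewer seeds.

### 4.5 The good entries

Fix $(\theta,t)$. Let $M_1$ be the sum of $|\alpha_i\alpha_{i'}|$ over ordered pairs of good indices, including $i=i'$, such that
$$g_{\theta,t}(z_\theta(i))=g_{\theta,t}(z_\theta(i'))\qquad\text{and}\qquad F_i(t)=F_{i'}(t).$$
Define $M_2$ in the same way, with the further condition $a_t(z_\theta(i))=a_t(z_\theta(i'))$. Since $a_t$ takes at most $A$ values, Cauchy–Schwarz gives $M_1\le AM_2$.

Expand $\|U\|^2$. The diagonal terms sum to $\mathbb E\|\beta^{\mathrm{good}}\|^2$. A pair $i\ne i'$ contributes only if it is counted in $M_1$ and $G_i(t')=G_{i'}(t')$. Given $(\theta,t)$, this last event has probability at most $r/Q$.

By Proposition 5(a), the two inner vectors have inner product $\lesssim d^{-1/2}$ in absolute value unless the pair is also counted in $M_2$. In that case we use the bound $1$. Thus
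$$\Big|\|U\|^2-\mathbb E\|\beta^{\mathrm{good}}\|^2\Big|\lesssim\frac1Q\,\mathbb E\big[d^{-1/2}M_1+M_2\big]\lesssim\frac A{Q\sqrt d}\,\mathbb EM_2.\tag{17}$$

To bound $M_2$, define for $z\in\mathbb F^{12}$ and $y\in\mathbb F_{B^{24}}$
$$D(z,y)=\sum_{i\in S_{\theta,z},\ F_i(t)=y}|\alpha_i|.$$
Apply Cauchy–Schwarz, with weights $\nu_\theta$, in each cell that is not overloaded:
$$M_2\le\sum_y\ \sum_{c\text{ not overloaded}}\Big(\sum_{\substack{z\text{ unpopular}\\\text{with cell }c}}D(z,y)\Big)^2\le\frac6{AB}\sum_z\frac{\sum_yD(z,y)^2}{\nu_\theta(z)}.$$

The weights $\nu_\theta$ do not depend on $t$. Distinct polynomials $F_i$ agree at fewer than $r$ points, so
$$\mathbb E_t\sum_yD(z,y)^2\le w_\theta(z)+\frac r{B^{24}}\Big(\sum_{i\in S_{\theta,z}}|\alpha_i|\Big)^2\le w_\theta(z)\Big(1+\frac{r|S_{\theta,z}|}{B^{24}}\Big).$$
Now use $\nu_\theta(z)\ge B^{-12}$, $\nu_\theta(z)\ge|S_{\theta,z}|/k$ and $\sum_zw_\theta(z)=1$. Since $B^{36}=A^{288}\le k$, we get
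$$\mathbb EM_2\le\frac6{AB}\Big(B^{12}+\frac{rk}{B^{24}}\Big)\lesssim\frac k{AB^{25}}.$$
Together with (17), (15) and (10), this gives
$$\big|\|U\|^2-\|\beta\|^2\big|\lesssim\frac k{R\sqrt d}+A^{-5}\lesssim\Gamma^{-1/4}.\tag{18}$$

### 4.6 Conclusion

By (16) and (18),
$$\big|\|\Phi\beta\|^2-\|\beta\|^2\big|\le\big|\|U\|^2-\|\beta\|^2\big|+2\|U\|\|V\|+\|V\|^2\lesssim\Gamma^{-1/8}.$$
Adding (13), we obtain
$$\big|\|\Phi\alpha\|^2-1\big|\lesssim\Gamma^{-1/8}\le k^{-5\varepsilon/2}.$$
By (2), the hidden factor is at most $k^\varepsilon$. Hence $\delta_k(\Phi)\le k^{-\varepsilon}$, which proves Theorem 1. ∎

## 5. What remains open

The exponential decay of $\varepsilon$ in $C$ comes from the recursion $L_{l+1}=L_l^4$. Each level of the tree must gain enough to pay for all the levels above it. It remains open whether one $\varepsilon>0$ works for every $C$, and whether explicit matrices can reach $m=k^{1+o(1)}$ with $N/m\to\infty$.

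## References

1. N. Alon and J. Spencer, *The Probabilistic Method*, Wiley, chapter on derandomization.
2. J. Bourgain, S. Dilworth, K. Ford, S. Konyagin and D. Kutzarova, Explicit constructions of RIP matrices and related problems, *Duke Math. J.* 159 (2011), 145–185.
3. E. Candès, The restricted isometry property and its implications for compressed sensing, *C. R. Math.* 346 (2008), 589–592.
4. R. DeVore, Deterministic constructions of compressed sensing matrices, *J. Complexity* 23 (2007), 918–925.
5. K. Ford, D. Kutzarova and G. Shakan, Explicit RIP matrices: an update, arXiv:2108.01794.
6. V. Guruswami, C. Umans and S. Vadhan, Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes, *J. ACM* 56 (2009), article 20.
7. R. Impagliazzo, L. Levin and M. Luby, Pseudo-random generation from one-way functions, *STOC* 1989.
8. C. Kümmerle and D. G. Mixon, Explicit restricted isometries with $k=m^{2/3-o(1)}$, arXiv:2611.14475.
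9. The convention for "explicit" used here is that of [8, Section 1].
10. D. G. Mixon, W. U. Bajwa and R. Calderbank, Frame coherence and sparse signal processing, arXiv:1105.4279.
11. N. Nisan and D. Zuckerman, Randomness is linear in space, *J. Comput. System Sci.* 52 (1996), 43–52.
12. R. Raz, Extractors with weak random seeds, *STOC* 2005.
13. S. Stevens and F. de Zeeuw, An improved point-line incidence bound over arbitrary fields, *Bull. London Math. Soc.* 49 (2017), 842–858.
14. T. Tao, Open question: deterministic UUP matrices, blog post, 2 July 2007.
15. D. Zuckerman, Linear degree extractors and the inapproximability of Max Clique and Chromatic Number, *Theory of Computing* 3 (2007), 103–128.
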